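\documentclass[leqno,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[authoryear,round]{natbib}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\F}{\mathbb{F}_p}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\corank}{corank}

\begin{document}

\title{Singularity of random Hankel and Toeplitz matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $H_n=(m_{i+j})_{i,j=0}^{n-1}$ be the Hankel matrix of a sequence of independent random variables. We show that for identically distributed, non-constant integer entries, in particular for random signs, $H_n$ is singular with probability $O(n^{-1/6}\log^3 n)$. This is deduced from a universality theorem over the field $\F$, $p$ an odd prime: for all non-degenerate entry distributions the law of the corank of $H_n$ converges exponentially fast to the limit known for uniform entries. Both results also hold for non-symmetric Toeplitz matrices.
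\end{abstract}

\section{Introduction}\label{sec1}

Hankel and Toeplitz matrices with independent entries are basic examples of random matrices with a linear structure, and much is known about their spectra. \cite{bryc} established the existence of limiting spectral distributions, \cite{senvirag} determined the growth of the largest eigenvalue in the Toeplitz case, and a recent account of the limit laws is given by \cite{bose}. Norms of inverses of Gaussian Toeplitz matrices are discussed in \cite{pan}.

This paper is concerned with a more elementary question, namely whether such a matrix is invertible. Let $m_0,m_1,\ldots$ be independent and identically distributed, and put
\[
H_n=(m_{i+j})_{i,j=0}^{n-1}.
\]
Reversing the order of the rows gives a non-symmetric Toeplitz matrix with independent diagonals, so the two models have the same rank. If $m_0$ has no atoms, then $\det H_n\neq0$ almost surely, and the interesting case is that of discrete entries such as random signs. For Bernoulli matrices with $n^2$ independent entries \cite{komlos} proved that the singularity probability tends to $0$. Exponential decay is due to \cite{kks}, and the exact exponent to \cite{tikh}. For symmetric matrices, convergence to $0$ was proved by \cite{ctv} and exponential decay by \cite{campos}. These arguments rely on the fresh randomness in each row, whereas a new row of $H_n$ contains a single new variable. \cite{meckes} treated circulant matrices, whose eigenvalues are explicit. For Hankel and Toeplitz matrices with random signs it has, to the best of our knowledge, remained open whether the singularity probability tends to $0$. We prove that
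\begin{equation}\label{1.1}
\PP(\det H_n=0)=O\big(n^{-1/6}\log^3 n\big)
\end{equation}
whenever $m_0$ is non-constant and is integer valued or takes finitely many complex values.

The estimate \eqref{1.1} is a consequence of a result over finite fields. For uniformly distributed entries in $\F$ the distribution of the rank of $H_n$ was found by \cite{daykin} [see also \cite{kaltofen} and \cite{elkies}]. We show that its limit is universal. If $p$ is an odd prime and the entries are independent, with point probabilities bounded away from $1$, then
\begin{equation}\label{1.2}
\PP(\corank H_n\ge \ell)=p^{1-2\ell}+O\Big(n^2\exp\Big(-\frac{cn}{p^6\log^{12}p}\Big)\Big),\qquad \ell\ge1 .
\end{equation}
In particular, $\PP(\det H_n=0)\to1/p$. For matrices with $n^2$ independent entries, universality of the singularity probability over a finite field is treated in \cite{kahnkomlos}.

Our starting point is the method by which \cite{dette} analysed Hankel determinants of random moment sequences. Following \cite{chang}, they replace the moments by coordinates which depend on them in a triangular way and are independent under the uniform distribution. The Hankel determinant is a product in these coordinates. This mechanism also works over $\F$, where it is known from the theory of linear complexity [see \cite{nied}]. It yields a tail bound for the corank under any non-degenerate distribution. It also yields the exact law of the corank if the later moments are uniform, whatever the earlier ones are.

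To exploit these two facts for general entries, we regard the moments as the steps of a random walk on a space of lattices over $\F((z))$. This is the function field version of the walk used to study Diophantine approximation on Cantor sets [see \cite{efs} and \cite{simmons}]. We adopt the three-step strategy which \cite{bhz} introduced over the real numbers: the distribution of the walk has positive dimension, a multiscale projection estimate raises the dimension until it is almost maximal, and almost maximal dimension implies equidistribution. Their second step rests on the projection theorem of \cite{bourgain}, whose literal analogue over $\F((z))$ is false because of subfields such as $\F((z^2))$. We prove a substitute by an entropy argument. We also organize the iteration around a concave barrier, so that all constants depend polynomially on $p$. This allows us to take $p$ as large as a power of $n$.

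Section \ref{sec2} contains the facts about moment sequences over $\F$ and their translation into the language of lattices. The universality statement \eqref{1.2} is proved in Section \ref{sec3}, and \eqref{1.1} is derived in Section \ref{sec4}. Standard properties of the entropy and two elementary estimates are collected in the Appendix.

\section{Moment sequences over finite fields}\label{sec2}

Throughout, $p$ is an odd prime and $\alpha\in(0,1)$ is fixed. The letters $c$ and $C$ denote positive constants which depend only on $\alpha$ and may change from line to line. A random variable $m$ in $\F$ is called \emph{balanced} if
\[
\max_{y\in\F}\PP(m=y)\le1-\alpha .
\]
In Sections \ref{sec2} and \ref{sec3}, random moments $m_0,m_1,\ldots$ are independent and balanced unless stated otherwise. They need not be identically distributed.

\subsection{Triangular coordinates and Hankel determinants}\label{sec21}

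A sequence $(m_i)_{i\ge0}$ in $\F$ defines a linear functional $\mathcal L$ on $\F[x]$ by $\mathcal L(x^i)=m_i$. An index $N$ is called \emph{normal} if $N=0$ or $\det H_N\ne0$. For a normal index there is a unique monic polynomial $Q_N$ of degree $N$ with $\mathcal L(x^iQ_N)=0$ for $i<N$, and it depends only on $m_0,\ldots,m_{2N-1}$. The role of the canonical moments is played by the quantities
\begin{equation}\label{coord}
\zeta_{N,i}=\mathcal L(x^iQ_N)=m_{N+i}+(\text{a function of }m_0,\ldots,m_{N+i-1}),\qquad i\ge N .
\end{equation}
The next lemma is classical, and we include its short proof.

\begin{lem}\label{product}
Let $N$ be normal and let $N'\le\infty$ be the least index greater than $N$ with $\zeta_{N,N'-1}\ne0$. Then
\[
\corank H_n=\min\{n-N,N'-n\}\qquad(N\le n\le N'),
\]
and $\det H_{N'}=\pm\zeta_{N,N'-1}^{\,N'-N}\det H_N$ if $N'<\infty$ (with $\det H_0=1$). In particular, $N'$ is the next normal index, and $\corank H_n$ is the distance from $n$ to the set of normal indices.
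\end{lem}

\begin{proof}
The matrix $H_n$ represents the form $(P,\tilde P)\mapsto\mathcal L(P\tilde P)$ on the polynomials of degree less than $n$. Consider the basis $1,\ldots,x^{N-1},Q_N,\ldots,x^{n-N-1}Q_N$. Since $\mathcal L(x^iQ_N)=0$ for $i\le N'-2$, the form is block diagonal in this basis, with blocks $H_N$ and $(\mathcal L(x^{i+j}Q_N^2))_{i,j=0}^{n-N-1}$. The entries of the second block vanish for $i+j<N'-N-1$ and equal $\zeta_{N,N'-1}$ for $i+j=N'-N-1$. Its rank is therefore $\max\{0,2(n-N)-(N'-N)\}$, and both formulas follow.
\end{proof}

\begin{lem}\label{law}
Let $m_0,m_1,\ldots$ be independent and $\ell\ge1$.
\begin{itemize}
\item[(a)] If all $m_i$ are balanced, then $\PP(\corank H_n\ge\ell)\le(1-\alpha)^{2\ell-1}\le e^{-\alpha\ell}$.
\item[(b)] If $\ell\le n$ and $m_i$ is uniformly distributed for all $i\ge n-\ell$, the other moments being arbitrary, then $\PP(\corank H_n\ge\ell)=p^{1-2\ell}$.
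\end{itemize}
\end{lem}

\begin{proof}
We may assume $\ell\le n$. By Lemma \ref{product}, $\corank H_n\ge\ell$ holds if and only if none of the $2\ell-1$ indices $j$ with $|j-n|<\ell$ is normal. Fix such an index $j$ and prescribe the set of normal indices below $j$, with largest element $N$. This event is determined by $m_0,\ldots,m_{N+j-2}$, and on it $j$ fails to be normal if and only if $\zeta_{N,j-1}=0$. By \eqref{coord} this happens for exactly one value of $m_{N+j-1}$. The conditional probability is thus at most $1-\alpha$ in case (a), and it is $1/p$ in case (b) because $N+j-1\ge n-\ell$.
\end{proof}

\subsection{A random walk on lattices}\label{sec22}

Put $z=1/x$, $A=\F[x]$, $\OO=\F[[z]]$ and $\LL=\F((z))$. The coefficient of $z^i$ in $f\in\LL$ is called its $i$th \emph{digit}, and $\ord f$ is the index of the first nonzero digit. A \emph{balanced polynomial of length $b$} is a random polynomial in $z$ of degree less than $b$ whose $b$ digits are independent and balanced. We write
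\[
a=\begin{pmatrix}z^{-1}&0\\0&z\end{pmatrix},\qquad
u(f)=\begin{pmatrix}1&f\\0&1\end{pmatrix},\qquad
G_r=\{g\in SL_2(\OO)\mid g\equiv I \bmod z^r\}.
\]
Each $G_r$ is a normal subgroup of $G_0=SL_2(\OO)$ of index at most $p^{3r}$, and $u(f)a^k=a^ku(z^{2k}f)$.

A \emph{lattice} is a set $\Lambda=gA^2$ with $g\in SL_2(\LL)$. Every lattice can be written as
\begin{equation}\label{birk}
\Lambda=\kappa a^kA^2,\qquad \kappa\in G_0,\quad k\ge0
\end{equation}
[see \cite{serre}, Chapter II, Section 1.6]. For each lattice we fix one such $\kappa$. The integer $k$ equals the dimension of $\Lambda\cap(z\OO)^2$ over $\F$. We call it the \emph{height} $\hgt\Lambda$. It is invariant under $G_0$. The stabilizer of $\Lambda$ in $G_0$ is conjugate to $G_0\cap a^kSL_2(A)a^{-k}$. This group is $SL_2(\F)$ for $k=0$ and has $(p-1)p^{2k+1}$ elements for $k\ge1$. Hence
\begin{equation}\label{stab}
\#\{g\in G_0\mid g\Lambda=\Lambda\}\le p^{2\hgt\Lambda+3}.
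\end{equation}
If $g\in G_0$ has first row $(g_1,g_2)$ with a unit $g_1$, then $g\,u(-g_2/g_1)$ is lower triangular, and conjugation by $a^j$ keeps it in $G_0$ for $j\ge0$. Consequently
\begin{equation}\label{row}
\hgt(a^jg\Lambda)=\hgt\big(a^ju(g_2/g_1)\Lambda\big).
\end{equation}

Now let $f\in\LL$ have $(i+1)$th digit $m_i$ for $0\le i\le 2n-2$. The lattice $a^nu(f)A^2$ consists of the vectors $(z^{-n}(P+Qf),z^nQ)$ with $P,Q\in A$. Such a vector lies in $(z\OO)^2$ if and only if $\deg Q<n$, $-P$ is the polynomial part of $Qf$, and $\mathcal L(x^iQ)=0$ for $i<n$. This shows that
\begin{equation}\label{dict}
\corank H_n=\hgt\big(a^nu(f)A^2\big).
\end{equation}
We therefore define $\Lambda_n=a^nu\big(\sum_{i=0}^{2n-2}m_iz^{i+1}\big)A^2$. For $n,j\ge1$ we have
\begin{equation}\label{walk}
\Lambda_{n+j}=a^ju(s)\Lambda_n,\qquad s=\sum_{i=0}^{2j-1}m_{2n-1+i}z^i,
\end{equation}
where $s$ is a balanced polynomial of length $2j$ which is independent of $m_0,\ldots,m_{2n-2}$. The following lemma says that the distribution of $\Lambda_n$ has positive dimension.

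\begin{lem}\label{frost}
For $1\le j<n$, $k\ge0$ and every $G_{4j}$-orbit $O$ of lattices,
\[
\PP(\Lambda_n\in O,\ \hgt\Lambda_{n-j}\le k)\le p^{2k+3}e^{-2\alpha j}.
\]
\end{lem}

\begin{proof}
Condition on $\Lambda=\Lambda_{n-j}$. If $a^ju(s')\Lambda=ga^ju(s)\Lambda$ with $g\in G_{4j}$, then the matrix $u(-s')a^{-j}ga^ju(s)$ fixes $\Lambda$. Since $a^{-j}ga^j\in G_{2j}$, this matrix belongs to $G_0$ and is congruent to $u(s-s')$ modulo $z^{2j}$. By \eqref{stab}, at most $p^{2k+3}$ values of $s$ lead to $O$. Each of them has probability at most $(1-\alpha)^{2j}$.
\end{proof}

The exact formula in Lemma \ref{law}(b) implies that the walk has almost the correct height distribution for most starting points.

\begin{lem}\label{var}
Let $r$ be even, $0\le k\le r/8$ and $1\le\ell\le r/8$. For a balanced polynomial $s$ of length $r$ define
\[
\Phi(\Lambda)=\PP\big(\hgt(a^{r/2}u(s)\Lambda)\ge\ell\big)-p^{1-2\ell}.
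\]
Then $\Phi$ is constant on $G_r$-orbits, and for the Haar probability measure on $G_0$
\[
\int_{G_0}\Phi(\kappa a^kA^2)^2\,d\kappa\le e^{-\alpha r/8}.
\]
\end{lem}

\begin{proof}
The first claim follows from $a^{r/2}G_ra^{-r/2}\subset G_0$. For $\sigma\in\OO$ let $\chi_\sigma(\kappa)$ be the indicator of $\hgt(a^{r/2}u(\sigma)\kappa a^kA^2)\ge\ell$, minus $p^{1-2\ell}$. Two independent copies $s,s'$ satisfy $\ord(s-s')>r/8$ with probability at most $e^{-\alpha r/8}$. As $|\chi_\sigma|\le1$, it suffices to prove that
\begin{equation}\label{orth}
\int_{G_0}\chi_s(\kappa)\chi_{s'}(\kappa)\,d\kappa=0\qquad\text{if } d:=\ord(s-s')\le r/8 .
\end{equation}
Put $\delta=s-s'$, let $t$ be uniformly distributed on $z\OO$, and let
\[
g_t=u(-s')\begin{pmatrix}1&0\\t&1\end{pmatrix}u(s').
\]
By \eqref{row} we have $\chi_{s'}(g_t\kappa)=\chi_{s'}(\kappa)$ and $\chi_s(g_t\kappa)=\chi_\sigma(\kappa)$, where $\sigma=s-\delta^2t/(1+\delta t)$ is uniformly distributed on $s+z^{2d+1}\OO$. By the invariance of the Haar measure, \eqref{orth} follows once we show that $\E\chi_\sigma(\kappa)=0$ for every fixed $\kappa$.

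Write $(1,\sigma)\kappa=(g_1,g_2)$. Whether $g_1$ is a unit does not depend on $t$. If it is, put $k'=k$. If it is not, replace $\kappa$ by $\kappa\big(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\big)$ and put $k'=-k$. In both cases the lattice is $\kappa a^{k'}A^2$, and $g_1$ is now a unit. Because $\det\kappa=1$, the map $\sigma\mapsto f=g_2/g_1$ is an isometry, so $f$ is uniformly distributed on a coset of $z^{2d+1}\OO$. By \eqref{row} and \eqref{dict},
\[
\hgt\big(a^{r/2}u(\sigma)\kappa a^{k'}A^2\big)=\hgt\big(a^{r/2+k'}u(z^{2k'}f)A^2\big)
\]
is the corank of a Hankel matrix of order $r/2+k'$. Its moments are independent, and they are uniform from the index $2d+2k'$ on. Since $r/2+k'-\ell\ge\max\{0,2d+2k'\}$, Lemma \ref{law}(b) gives $\E\chi_\sigma(\kappa)=0$.
\end{proof}

\section{Universality of the rank distribution}\label{sec3}

The aim of this section is the following result.

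\begin{thm}\label{main}
Let $p$ be an odd prime and let $m_0,m_1,\ldots$ be independent balanced random variables in $\F$. Then for all $n,\ell\ge1$
\[
\big|\PP(\corank H_n\ge\ell)-p^{1-2\ell}\big|\le Cn^2\exp\Big(-\frac{cn}{p^6\log^{12}p}\Big),
\]
where $c,C>0$ depend only on $\alpha$.
\end{thm}

In view of Lemma \ref{var} we have to show that, outside a negligible event, no $G_r$-orbit has probability much larger than $p^{-3r}$. We first prove a projection estimate and then apply it to one stretch of the walk. In this section
\begin{equation}\label{par}
\eta=\frac{\alpha}{100},\qquad
\varepsilon=\frac{c_0}{p^2\log^3p},\qquad
w=\Big\lfloor\frac{\eta b}{300\log p}\Big\rfloor,
\end{equation}
where $c_0=c_0(\alpha)>0$ is sufficiently small and $b$ is an even integer so large that $w\ge1$.

\subsection{Entropy of random projections}\label{sec31}

We identify $R_b=\OO/z^b\OO$ with the polynomials in $z$ of degree less than $b$, and put $\ord 0=b$ in this ring. For $V=(V_0,V_1,V_2)\in R_b^3$ and $s,t\in R_b$ define
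\[
\beta_V(s,t)=V_0+V_1(s+t)+V_2st,\qquad \pi_sV=(V_0+V_1s,\ V_1+V_2s).
\]
Note that $\pi_sV$ determines $\beta_V(s,t)$ for every $t$. We denote Shannon entropy, mutual information and relative entropy by $\Ent$, $I$ and $D$. Given the distribution $\nu$ of a balanced polynomial of length $b$, we write
\[
\Delta(s\mid\xi)=D(P_{\xi,s}\,\|\,P_\xi\otimes\nu).
\]
This quantity measures how far $s$ is from being $\nu$-distributed and independent of $\xi$. Its properties are listed in the Appendix.

\begin{prop}\label{proj}
Let $Y$, $V\in R_b^3$ and $s\in R_b$ be random variables with finitely many values such that $\Delta(s\mid Y,V)\le B$, where $B\ge1$. Then
\begin{align}
\Ent(\beta_V(s,s)\mid Y,s)&\ge\tfrac13\Ent(V\mid Y)-CB\log p,\label{p1}\\
\Ent(\pi_sV\mid Y,s)&\ge\tfrac23\Ent(V\mid Y)-CB\log p.\label{p2}
\end{align}
If in addition
\begin{equation}\label{hyp}
\Ent(V\mid Y)\le\big(3\log p-\tfrac\eta2\big)b,\qquad
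\sum_y\max_v\PP(Y=y,\ V\equiv v\bmod z^w)\le e^{-\alpha w/16},
\end{equation}
then
\begin{equation}\label{p3}
\Ent(\pi_sV\mid Y,s)\ge\tfrac23\Ent(V\mid Y)+3\varepsilon b-CB\log p .
\end{equation}
\end{prop}

\begin{proof}
Let $s_1,s_2,s_3$ be conditionally independent copies of $s$ given $(Y,V)$, and let $\mathbf s=(s_1,s_2,s_3)$. The distribution of $(Y,V,\mathbf s)$ has relative entropy at most $3B$ with respect to $P_{Y,V}\otimes\nu^{\otimes3}$. Under $\nu^{\otimes 2}$ the variable $\exp(\frac\alpha2\ord(s_1-s_2))$ has expectation at most $C$. Thus \eqref{dv} and \eqref{delta} give
\begin{equation}\label{small}
\Ent(V\mid Y,\mathbf s)\ge\Ent(V\mid Y)-3B,\qquad \E\ord(s_i-s_j)\le CB\quad(i\ne j).
\end{equation}

\emph{Proof of \eqref{p1} and \eqref{p2}.} Put $X_{ij}=\beta_V(s_i,s_j)$. The linear maps sending $V$ to $(X_{11},X_{22},X_{33})$ and to $(X_{12},X_{13},X_{23})$ have determinants $\pm2\prod_{i<j}(s_i-s_j)$ and $\pm\prod_{i<j}(s_i-s_j)$. The kernel of such a map is annihilated by its determinant, so it has at most $p^{3\ord\det}$ elements. Since $p$ is odd, \eqref{small} shows that both triples have entropy at least $\Ent(V\mid Y)-CB\log p$ given $(Y,\mathbf s)$. For the first triple this entropy is at most $3\Ent(\beta_V(s,s)\mid Y,s)$, which proves \eqref{p1}.

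Let $E_j$ be the joint entropy of $j$ of the variables $X_{12},X_{13},X_{23}$ given $(Y,\mathbf s)$. By symmetry it does not depend on which ones are chosen. Put
\[
\iota=I(X_{12};X_{13}\mid Y,\mathbf s)=2E_1-E_2\ge0 .
\]
Submodularity gives $2E_2\ge E_3+E_1$, that is, $3E_2\ge2E_3+\iota$. Therefore
\begin{equation}\label{han}
\Ent(\pi_sV\mid Y,s)\ge E_2\ge\tfrac23\Ent(V\mid Y)+\tfrac13\iota-CB\log p,
\end{equation}
and \eqref{p2} follows.

\emph{Proof of \eqref{p3}.} If $E_2\ge\frac23\Ent(V\mid Y)+\eta b/6$, there is nothing to prove. By \eqref{hyp} we may thus assume that $E_2\le(2\log p-\eta/6)b$, and we will bound $\iota$ from below. Put
\[
T=(Y,s_1,s_2),\qquad X=X_{12},\qquad Z=V_1+V_2s_1,
\]
so that $X_{13}=X+(s_3-s_2)Z$. We have $I(T,V;s_3)\le\Delta(s_3\mid T,V)\le B$. Together with \eqref{small} and $E_2-E_1\le E_2/2$ this yields
\begin{equation}\label{defic}
\Ent(Z\mid X,T)\le E_2-E_1+CB\log p\le\big(\log p-\tfrac{\eta}{12}\big)b+CB\log p .
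\end{equation}

We now resample $(X,Z)$ repeatedly along random lines. (Conditionally independent copies are a familiar tool in entropic sumset theory; see \cite{tao}.) Let $M=\lceil p^2\log(50p/\eta)/(4\alpha)\rceil$ and start with $(X_0,Z_0)=(X,Z)$. For $i=1,\ldots,M$ perform two steps, keeping $T$ fixed.
\begin{itemize}
\item Draw $t_i$ from the conditional distribution of $s_3$ given $T$ and $(X,Z)=(X_{i-1},Z_{i-1})$.
\item Draw $(X_i,Z_i)$ from the conditional distribution of $(X,Z)$ given $T$, $s_3=t_i$ and $X_{13}=X_{i-1}+(t_i-s_2)Z_{i-1}$.
\end{itemize}
By induction, both $(T,X_{i-1},Z_{i-1},t_i)$ and $(T,X_i,Z_i,t_i)$ are distributed as $(T,X,Z,s_3)$, and
\begin{equation}\label{line}
X_i-X_{i-1}+(t_i-s_2)(Z_i-Z_{i-1})\equiv0\bmod z^b .
\end{equation}
Let $P$ be the distribution of $\omega=(T,X_0,Z_0,t_1,X_1,\ldots,t_M,X_M)$.

We compare $P$ with the following distribution $Q$ of $\omega$. The variable $Y$ keeps its distribution, and $V^{(0)},\ldots,V^{(M)}$ are conditionally independent copies of $V$ given $Y$. Independently of these, $s_1,s_2,t_1,\ldots,t_M$ are independent with distribution $\nu$. Finally, $X_i=\beta_{V^{(i)}}(s_1,s_2)$ and $Z_0=V^{(0)}_1+V^{(0)}_2s_1$.

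To estimate $D(P\|Q)$ we use the chain rule. By convexity, the terms can only increase if under $P$ we also condition on the earlier variables $Z_j$. The triple $(T,X_0,Z_0)$ contributes at most $2B$, and each $t_i$ at most $\Delta(s_3\mid T,X,Z)\le B$. Each $X_i$ contributes at most
\[
I(X;s_3,X_{13}\mid T)+\E\, D(P_{X\mid T}\,\|\,Q_{X_0\mid T})\le(B+\iota)+2B .
\]
Hence
\begin{equation}\label{kl}
D(P\|Q)\le M(\iota+6B).
\end{equation}

Next we construct a test function which distinguishes $P$ from $Q$. Let $\mathcal G$ be the event that $\ord(t_i-s_2)<w$ and $\ord(X_i-X_{i-1})<3w$ for all $i$. On $\mathcal G$ define
\[
\hat Z=Z_0-\sum_{i=1}^M\frac{X_i-X_{i-1}}{t_i-s_2}\in\LL .
\]
Let $q(\cdot\mid X,T)$ denote the conditional distribution of $Z$ given $(X,T)$, chosen arbitrarily where it is undefined. Put
\[
F(\omega)=\begin{cases}
b\log p+\log q(\hat Z+z^{b-w}\OO\mid X_M,T)&\text{on }\mathcal G,\\
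b\log p&\text{otherwise.}
\end{cases}
\]
In the resampling scheme, \eqref{line} shows that $Z_M\in\hat Z+z^{b-w}\OO$ on $\mathcal G$. So $F\ge b\log p+\log q(\{Z_M\}\mid X_M,T)$ in all cases, and \eqref{defic} gives
\begin{equation}\label{lower}
\E_PF\ge\eta b/12-CB\log p .
\end{equation}

Under $Q$, the probability of $V^{(i)}\equiv V^{(i-1)}\bmod z^w$ is at most $e^{-\alpha w/16}$ by \eqref{hyp}. Otherwise $U=V^{(i)}-V^{(i-1)}$ has a component of order less than $w$. Applying Lemma \ref{digits}(a) first to $s_1$ and then to $s_2$, we see that, except with probability $2e^{-\alpha w}$, the vector $\pi_{s_1}U$ has a component of order less than $2w$ and $\ord\beta_U(s_1,s_2)<3w$. Moreover, $\ord(t_i-s_2)\ge w$ has probability at most $e^{-\alpha w}$. Consequently
\begin{equation}\label{bad}
Q(\mathcal G^c)\le4Me^{-\alpha w/16}.
\end{equation}
Now condition under $Q$ on everything except the digits of $t_1,\ldots,t_M$ of index at least $w$. This determines $T$, $X_M$ and whether $\mathcal G$ occurs. On $\mathcal G$, the map $g_i(t)=(X_i-X_{i-1})/(t-s_2)$ satisfies, for all possible values $t\ne t'$ of $t_i$,
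\[
\ord(g_i(t)-g_i(t'))=\ord(t-t')+d_i,\qquad d_i=\ord(X_i-X_{i-1})-2\ord(t_i-s_2),
\]
where $-2w<d_i<3w$. Lemma \ref{digits}(b) and the choice of $w$ and $M$ yield
\begin{equation}\label{good}
\E_Q[e^F;\mathcal G]\le p^b\big(p^{-1}+e^{-4\alpha M/p^2}\big)^{b-6w}\le p^{6w}\big(1+\tfrac{\eta}{50}\big)^b\le e^{\eta b/25}.
\end{equation}

Let $\gamma=\alpha w/(16b\log p)$, so that $c/\log^2p\le\gamma\le1/\log p$. By \eqref{bad}, \eqref{good} and Jensen's inequality,
\[
\E_Qe^{\gamma F}\le4M+e^{\gamma\eta b/25}\le5Me^{\gamma\eta b/25}.
\]
We apply \eqref{dv} to $\gamma F$ and insert \eqref{kl} and \eqref{lower}. The result is
\[
\gamma\Big(\frac{\eta b}{12}-CB\log p\Big)\le M(\iota+6B)+\log(5M)+\frac{\gamma\eta b}{25}.
\]
Since $M\le Cp^2\log p$, we obtain $\iota\ge cb/(p^2\log^3p)-CB$. For small $c_0$, assertion \eqref{p3} now follows from \eqref{han}.
\end{proof}

\subsection{Increasing the dimension}\label{sec32}

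From now on we put
\begin{equation}\label{B}
B=c_1\varepsilon b/\log p
\end{equation}
with a sufficiently small constant $c_1=c_1(\alpha)>0$, and we assume $B\ge1$. Let $R$ be a positive integer and $\varphi$ a function on $[0,R]$. An event $\Omega$ is called \emph{$\varphi$-regular at time $n$} if it is determined by $m_0,\ldots,m_{2n-2}$, if $\hgt\Lambda_n\le B/\alpha$ on $\Omega$, and if
\[
\PP(\Omega,\ \Lambda_n\in O)\le e^{-\varphi(r)}
\]
for all integers $0\le r\le R$ and all $G_r$-orbits $O$.

\begin{prop}\label{step}
Assume that $\alpha/4\le\varphi'\le3\log p-\eta$ and that $\varphi'$ is Lipschitz continuous with constant $\varepsilon/b$. Let $\Omega$ be $\varphi$-regular at time $n$, and let $2b\le r\le R-b$. Call a $G_r$-orbit $O$ heavy if
\[
\PP(\Omega,\ \Lambda_{n+b/2}\in O)>e^{-\varphi(r)-\varepsilon b}.
\]
Then $\PP(\Omega,\ \Lambda_{n+b/2}\text{ lies in a heavy orbit})\le2e^{-B}$.
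\end{prop}

\begin{proof}
Suppose that the last event has probability greater than $2e^{-B}$. Call a $G_{r-b}$-orbit $O$ \emph{large} if $\PP(\Omega,\Lambda_n\in O)\ge e^{-\varphi(r-b)-\alpha w/16}$, and split the event according to whether the orbit of $\Lambda_n$ is large. One of the two parts has probability at least $e^{-B}$. We call it $\Omega'$ and compute all entropies under $\PP(\cdot\mid\Omega')$.

Write $\Lambda_{n+b/2}=a^{b/2}u(s)\Lambda_n$ as in \eqref{walk}, and let $\nu$ be the unconditional distribution of $s$. Then $\Delta(s\mid\Lambda_n)\le B$. Write $\Lambda_n=\kappa a^kA^2$ as in \eqref{birk}, and put
\[
Y_\rho=(k,\ \kappa\bmod z^\rho),\qquad h(\rho)=\Ent(Y_\rho).
\]
Since $Y_\rho$ determines the orbit $G_\rho\Lambda_n$, regularity implies
\begin{equation}\label{hlow}
h(\rho)\ge\varphi(\rho)-B\qquad(0\le\rho\le R).
\end{equation}

Given $s$, the orbit $G_r\Lambda_{n+b/2}$ carries the same information as the orbit $L_s\Lambda_n$, where $L_s=u(-s)Lu(s)$ and
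\[
L=a^{-b/2}G_ra^{b/2}=G_0\cap\begin{pmatrix}1+z^r\OO&z^{r+b}\OO\\ z^{r-b}\OO&1+z^r\OO\end{pmatrix}.
\]
The orbit $L_s\Lambda_n$ determines $k$, and by \eqref{stab} it leaves at most $p^{2B/\alpha+3}$ possibilities for the coset $L_s\kappa$. There are at most $e^{\varphi(r)+\varepsilon b}$ heavy orbits, and so
\begin{equation}\label{upper}
\Ent(k,L_s\kappa\mid s)\le\varphi(r)+\varepsilon b+CB\log p .
\end{equation}

For a lower bound we linearize on two ranges of scales. For $\rho\in\{r-b,r\}$ fix a representative $\kappa_\rho\in G_0$ of each class modulo $z^\rho$, and write $\kappa=(I+z^\rho W)\kappa_\rho$. As $\rho\ge b$, the trace of $W$ vanishes modulo $z^b$. Put
\[
V^{[\rho]}=(W_{12},-W_{11},-W_{21})\bmod z^b .
\]
Then $(Y_\rho,V^{[\rho]})$ and $Y_{\rho+b}$ determine each other, so $\Ent(V^{[\rho]}\mid Y_\rho)=h(\rho+b)-h(\rho)$. Modulo $z^b$, the row $(1,s)W$ equals $\pi_sV^{[\rho]}$ up to order and signs, and the upper right entry of $u(s)Wu(-s)$ equals $\beta_{V^{[\rho]}}(s,s)$.

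Given $s$, the pair $(k,L_s\kappa)$ determines $Y_{r-b}$, because $L_s\subset G_{r-b}$. It also determines $(1,s)\kappa\bmod z^r$, and hence $\pi_sV^{[r-b]}$. Both quantities are functions of $(Y_r,s)$. If $\kappa$ and $\tilde\kappa$ are congruent modulo $z^r$, then $\tilde\kappa\kappa^{-1}\equiv I+z^r(\tilde W-W)\bmod z^{r+b}$. The condition on the upper right entry in $L$ therefore shows that $(Y_r,s,L_s\kappa)$ determines $\beta_{V^{[r]}}(s,s)$. The chain rule now gives
\begin{align}
\Ent(k,L_s\kappa\mid s)&\ge\Ent(Y_{r-b}\mid s)+\Ent(\pi_sV^{[r-b]}\mid Y_{r-b},s)+\Ent(\beta_{V^{[r]}}(s,s)\mid Y_r,s)\notag\\
&\ge\tfrac13\big(h(r-b)+h(r)+h(r+b)\big)-CB\log p\label{avg}\\
&\ge\varphi(r)-\tfrac13\varepsilon b-CB\log p .\notag
\end{align}
Here the second line follows from $\Ent(Y_{r-b}\mid s)\ge h(r-b)-B$, \eqref{p1} and \eqref{p2}. The third follows from \eqref{hlow} and the Lipschitz condition on $\varphi'$. We claim that the final bound can be increased by $3\varepsilon b$, and distinguish three cases.

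\smallskip
\noindent{\bf (1)} The orbit of $\Lambda_n$ is not large on $\Omega'$. Then \eqref{hlow} improves by $\alpha w/16$ at $\rho=r-b$, and we gain $\alpha w/48\ge3\varepsilon b$.

\smallskip
\noindent{\bf (2)} We have $h(r)-h(r-b)>(3\log p-\eta/2)b$. Since $\varphi'\le3\log p-\eta$, it follows that $h(r)\ge\varphi(r)+\eta b/2-B$, and we gain $\eta b/6\ge3\varepsilon b$.

\smallskip
\noindent{\bf (3)} In the remaining case, the first condition in \eqref{hyp} holds for $Y=Y_{r-b}$ and $V=V^{[r-b]}$. There are at most $e^{\varphi(r-b)+\alpha w/16}$ large orbits, and each corresponds to at most $p^{2B/\alpha+3}$ values of $Y$. The pair $(Y,V\bmod z^w)$ determines the orbit $G_{r-b+w}\Lambda_n$, so each of its values has probability at most $e^{B-\varphi(r-b+w)}$. Because $\varphi'\ge\alpha/4$, the sum in \eqref{hyp} is at most
\[
\exp\big(CB\log p+\tfrac{\alpha w}{16}-\tfrac{\alpha w}{4}\big)\le e^{-\alpha w/16}
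\]
for small $c_1$. Thus \eqref{p3} can be used in place of \eqref{p2} in \eqref{avg}.

\smallskip
This proves the claim. Comparison with \eqref{upper} gives $\frac53\varepsilon b\le CB\log p$, which contradicts \eqref{B} if $c_1$ is small.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{sec33}

We apply Proposition \ref{step} to vertical translates of the concave function
\[
\psi(r)=\int_0^r\max\Big\{\frac\alpha4,\ 3\log p-\eta-\frac{\varepsilon y}{b}\Big\}\,dy\ \le\ \frac{\alpha r}4+\frac{5b\log^2p}{\varepsilon}.
\]
Let $R=\lceil C_1b\varepsilon^{-1}\log^2p\rceil$ and $j=\lfloor(R-b)/4\rfloor$. If $C_1=C_1(\alpha)$ is sufficiently large, then
\begin{equation}\label{bdry}
p^{2B/\alpha+3}e^{-2\alpha j}\le e^{Cb-\alpha R/2}\le e^{-\psi(R)}.
\end{equation}
Put $N=\lceil\psi(R)/(\varepsilon b)\rceil$ and $r_*=b\lceil6\eta^{-1}\log p\rceil$. Then $r_*\le R$ and
\[
R+\frac{Nb}2+\frac{r_*}2\le C_2\,b\,\varepsilon^{-2}\log^2p
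\]
for a constant $C_2=C_2(\alpha)$. Given $n$, let $b$ be the largest even integer for which the right-hand side is at most $n$. The theorem is trivial if $n/(p^6\log^{12}p)$ is bounded by a constant. We may therefore assume that $w\ge1$, $B\ge1$ and
\begin{equation}\label{Bn}
B\ge\frac{c\,n\,\varepsilon^3}{\log^3p}\ge\frac{c\,n}{p^6\log^{12}p}.
\end{equation}
For $i=0,\ldots,N$ define
\[
n_i=n-\frac{r_*}2-\frac{(N-i)b}2\ \ge R,\qquad
\varphi_i=\psi-6b\log p-(N-i)\varepsilon b .
\]

We construct decreasing events $\Omega_i$ which are $\varphi_i$-regular at time $n_i$. Since $\varphi_0\le0$ on $[0,R]$, we can take $\Omega_0=\{\hgt\Lambda_{n_0}\le B/\alpha\}$. To obtain $\Omega_{i+1}$, remove from $\Omega_i$ the exceptional events of Proposition \ref{step} for all $2b\le r\le R-b$, and also the events
\[
\{\hgt\Lambda_{n_{i+1}}>B/\alpha\},\qquad\{\hgt\Lambda_{n_{i+1}-j}>B/\alpha\}.
\]
For $2b\le r\le R-b$ the required bound on the probability of a $G_r$-orbit then holds by construction, as $\varphi_{i+1}=\varphi_i+\varepsilon b$. For $r<2b$ it is trivial, because $\varphi_{i+1}(r)\le0$. For $r>R-b$ it follows from Lemma \ref{frost} and \eqref{bdry}. By \eqref{dict} and Lemma \ref{law}(a), each of the events concerning the height has probability at most $e^{-B}$. Hence
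\begin{equation}\label{omega}
\PP(\Omega_N^c)\le CNRe^{-B}\le Cn^2e^{-B}.
\end{equation}

For small $c_0$ we have $\varepsilon r_*/b\le\eta$, and $6b\log p\le\eta r_*$ by definition. Thus $\varphi_N(r_*)\ge(3\log p-3\eta)r_*$, which means that
\begin{equation}\label{full}
\PP(\Omega_N,\ \Lambda_{n_N}\in O)\le p^{-3r_*}e^{3\eta r_*}
\end{equation}
for every $G_{r_*}$-orbit $O$. For small $c_1$ we also have $B\le\alpha r_*/32$.

If $\ell>r_*/8$, then $\PP(\corank H_n\ge\ell)$ and $p^{1-2\ell}$ are both at most $e^{-\alpha\ell}\le e^{-B}$. If $\ell\le r_*/8$, let $\Phi$ be the function of Lemma \ref{var} for $r=r_*$ and for the polynomial $s$ which leads from $\Lambda_{n_N}$ to $\Lambda_n$. By \eqref{dict} and \eqref{walk},
\[
\PP(\corank H_n\ge\ell)-p^{1-2\ell}=\E\,\Phi(\Lambda_{n_N}).
\]
The bound \eqref{full}, the Cauchy--Schwarz inequality and Lemma \ref{var} yield
\begin{align*}
\E\big[|\Phi(\Lambda_{n_N})|;\Omega_N\big]
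&\le\sum_{0\le k\le B/\alpha}\ \sum_{\kappa\in G_0/G_{r_*}}p^{-3r_*}e^{3\eta r_*}\,|\Phi(\kappa a^kA^2)|\\
&\le\Big(\frac B\alpha+1\Big)e^{3\eta r_*-\alpha r_*/16}\ \le\ Cne^{-B}.
\end{align*}
Since $|\Phi|\le1$, the theorem follows from \eqref{omega} and \eqref{Bn}. \qed

\section{Singularity in characteristic zero}\label{sec4}

The error term in Theorem \ref{main} is small for primes almost as large as $n^{1/6}$. Reduction modulo such a prime gives the result announced in \eqref{1.1}.

\begin{thm}\label{sing}
Let $m_0,m_1,\ldots$ be independent copies of a non-constant random variable which is integer valued or takes finitely many complex values. Then there is a constant $C$, depending only on its distribution, such that for all $n\ge2$
\[
\PP\big(\det(m_{i+j})_{i,j=0}^{n-1}=0\big)=\PP\big(\det(m_{n-1-i+j})_{i,j=0}^{n-1}=0\big)\le Cn^{-1/6}\log^3n .
\]
\end{thm}

\begin{proof}
The two matrices differ only in the order of their rows. Choose values $y_1\ne y_2$ which are both taken with probability at least $\alpha>0$. We may assume that $n$ is large, and we put $x_n=n^{1/6}/\log^3n$.

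In the integer valued case choose a prime $p\in[x_n,2x_n]$. Then $y_1\not\equiv y_2\bmod p$, so the reductions of the $m_i$ modulo $p$ are balanced.

If $m_0$ takes values in a finite set $S\subset\mathbb C$, the Nullstellensatz provides a homomorphism from the ring $\mathbb Z[S,(y_1-y_2)^{-1}]$ to a number field. For all but finitely many primes $p$ which split completely in this field, we can compose it with the reduction modulo a prime ideal above $p$. This gives a homomorphism to $\F$ which separates $y_1$ and $y_2$, so the images of the $m_i$ are balanced. By Chebotarev's density theorem there is such a prime in $[x_n,2x_n]$ for large $n$.

In both cases $\det H_n=0$ implies that the image of $H_n$ over $\F$ is singular. Theorem \ref{main} with $\ell=1$ gives
\[
\PP(\det H_n=0)\le\frac1p+Cn^2e^{-c\log^6n}\le Cn^{-1/6}\log^3n. \qedhere
\]
\end{proof}

\begin{rem}
We do not expect the exponent $1/6$ to be optimal. For random signs the event $m_0=\ldots=m_n$ gives the lower bound $2^{-n}$, and we leave open whether the singularity probability decays exponentially. Symmetric Toeplitz matrices are not covered, since reversing their rows gives Hankel matrices with dependent moments. The prime $2$ is excluded from Theorem \ref{main} because the proof of \eqref{p1} fails in characteristic $2$.
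\end{rem}

\appendix
\section{Auxiliary results}\label{app}

We use the chain rules for entropy and relative entropy, the submodularity of the entropy, and the convexity and data processing properties of the relative entropy [see \cite{cover}, Chapter 2]. For probability measures $P,Q$ on a finite set and a function $F$ with values in $[-\infty,\infty)$, Jensen's inequality gives
\begin{equation}\label{dv}
\E_PF\le D(P\|Q)+\log\E_Qe^F .
\end{equation}
The quantity $\Delta$ of Section \ref{sec31} satisfies
\begin{equation}\label{delta}
I(\xi;s)\ \le\ I(\xi;s)+D(P_s\|\nu)\ =\ \Delta(s\mid\xi)\ \le\ D(P_{\xi,s}\,\|\,\mu\otimes\nu)
\end{equation}
for every probability measure $\mu$, and it does not increase if $\xi$ is replaced by a function of $\xi$. In particular, suppose that $s$ has distribution $\nu$ and is independent of $\xi$. After conditioning on an event of probability at least $e^{-B}$, the distribution of $(\xi,s)$ has density at most $e^B$ with respect to the original product measure, so that $\Delta(s\mid\xi)\le B$.

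\begin{lem}\label{digits}
Let $w\ge1$ and $b>6w$ be integers.
\begin{itemize}
\item[(a)] Let $s$ be a balanced polynomial of length $b$, and let $f_0,f_1\in\OO$ satisfy $d=\min\{\ord f_0,\ord f_1\}<\infty$. Then
\[
\PP\big(\ord(f_0+f_1s)\ge d+w\big)\le e^{-\alpha w}.
\]
\item[(b)] Let $t_1,\ldots,t_M$ be polynomials in $z$ of degree less than $b$ whose digits of index less than $w$ are fixed, and whose digits of index $w,\ldots,b-1$ are all independent and balanced. Suppose that the $\LL$-valued maps $g_i$ satisfy
\[
\ord(g_i(t)-g_i(t'))=\ord(t-t')+d_i
\]
for all possible values $t\neq t'$ of $t_i$, where $-2w<d_i<3w$. Then for every $f\in\LL$
\[
\PP\Big(\sum_{i=1}^Mg_i(t_i)\in f+z^{b-w}\OO\Big)\le\big(p^{-1}+e^{-4\alpha M/p^2}\big)^{b-6w}.
\]
\end{itemize}
\end{lem}

\begin{proof}
(a) If $\ord f_1>d$, the event is empty. Otherwise it determines the first $w$ digits of $s$.

(b) If $m,m'$ are independent copies of a balanced variable and $y\in\F\setminus\{0\}$, then
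\[
\big|\E e^{2\pi\mathrm{i}ym/p}\big|^2=\E\cos\frac{2\pi y(m-m')}p\le1-\alpha\Big(1-\cos\frac{2\pi}p\Big)\le1-\frac{8\alpha}{p^2}.
\]
By Fourier inversion, a sum of $M$ independent balanced variables takes each value with probability at most $p^{-1}+e^{-4\alpha M/p^2}$.

Let $4w\le l<b-2w$, so that $w<l-d_i<b$ for all $i$. Condition on the digits of $t_i$ of index less than $l-d_i$, for every $i$. This determines the digits of $g_i(t_i)$ of index less than $l$. The $l$th digit of $g_i(t_i)$ is then a bijective function of the $(l-d_i)$th digit of $t_i$. Hence the $l$th digit of $\sum_ig_i(t_i)$ is conditionally a sum of $M$ independent balanced variables. Multiplying the resulting bounds over the $b-6w$ values of $l$ proves the assertion.
\end{proof}

\end{document}
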